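\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Non-criticality Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\gT}{\mathfrak{T}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\End}{\operatorname{End}}
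\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\rig}{\mathrm{rig}}

\title[Non-criticality of Hilbert cusp forms of weight two]{Non-criticality of Hilbert cusp forms of weight two\\ and the trivial zero conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a Hilbert newform of parallel weight two, without complex multiplication, which is attached to an abelian variety. We prove that every regular $p$-refinement of $\pi$ is non-critical at every $p$-adic embedding, whatever the prime, the level and the slope. At supercuspidal places we show that the Hodge filtration is transcendental. For odd $p$ and non-solvable residual image, this removes the non-criticality hypothesis from the trivial zero theorem of Barrera, Dimitrov and Jorza in weight two.

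The proof rests on an analytic subgroup theorem in which an abelian subvariety of the special fibre plays the role of a period.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a totally real field and let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2$ over $F$, with $p$-adic Galois representation $V_\pi$. A $p$-adic $L$-function is attached to $\pi$ together with a refinement $\widetilde\pi$, which singles out a stable line in the Weil--Deligne representation of $V_\pi$ at each place $v$ above $p$. For each embedding $\tau$ of $F_v$ in $\Qb_p$ the Hodge filtration provides a second line in the same plane. The refinement is \emph{critical at $\tau$} when the two lines coincide.

Such a coincidence is expected to be the only obstruction to comparing classical and overconvergent cohomology at a regular $\widetilde\pi$. That comparison is the standing hypothesis of Barrera, Dimitrov and Jorza \cite{BDJ}. From it they obtain the \'etaleness of the eigenvariety, the $p$-adic $L$-function and the trivial zero formula. It holds when the slopes are small, but this criterion is weak as soon as $F_v\neq\Q_p$. In weight two it then covers at most one of the two refinements of an unramified $\pi_v$, and neither of them if the two slopes are equal. The following statement extends to totally real fields a question of Coleman \cite{Co} and Greenberg.

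\begin{conjecture}
If $\pi$ does not have complex multiplication, then no regular refinement of $\pi$ is critical at any embedding.
\end{conjecture}

We prove this for the forms of parallel weight two which are \emph{geometric}, meaning attached to an abelian variety (see Definition \ref{d:geometric}). A form of parallel weight two is geometric if $[F:\Q]$ is odd or if it belongs to the discrete series at some finite place.

In the statement below $S_p$ is the set of places above $p$. We let $\St_p\subset S_p$ be the set of places where $\pi_v$ is a twist of the Steinberg representation, and $E\subset\St_p$ the set of those where the twist is trivial.

\begin{maintheorem}[Theorems \ref{t:galois} and \ref{t:coh}]
Let $\pi$ be geometric of parallel weight two and without complex multiplication. Let $p$ be any prime, $v\in S_p$ and $\tau:F_v\hookrightarrow\Qb_p$.
\begin{enumerate}
\item No regular refinement of $\pi_v$ is critical at $\tau$.
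\item If $\pi_v$ is supercuspidal, then the Hodge line at $\tau$ is a transcendental point of the projective line of the Weil--Deligne representation.
\item Suppose that $p$ is odd, that $\pi$ has trivial central character and Iwahori fixed vectors above $p$, and that the reduction of $V_\pi$ has non-solvable image. Then every regular refinement $\widetilde\pi$, with $U_{\varpi_v}$-eigenvalues $\alpha_v$, is non-critical in the cohomological sense of \cite{BDJ}. Hence the eigenvariety is \'etale over the weight space at $\widetilde\pi$, the function $L_p(\widetilde\pi,s)$ vanishes to order at least $e=|E|$ at $s=1$, and
\begin{equation}\label{eq:tz}
L_p^{(e)}(\widetilde\pi,1)=e!\,\mathscr L(\widetilde\pi)\cdot\frac{L(\pi,\frac12)}{\Omega_{\widetilde\pi}}\cdot 2^{|\St_p\setminus E|}\prod_{v\in S_p\setminus\St_p}(1-\alpha_v^{-1})^2,
\end{equation}
where $\mathscr L(\widetilde\pi)$ and $\Omega_{\widetilde\pi}$ are the $\mathscr L$-invariant and the period of \cite{BDJ}.
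\end{enumerate}
\end{maintheorem}

When there is a trivial zero, $\pi$ has a Steinberg place, so it is automatically geometric and without complex multiplication. We do not prove the conjecture in higher weight, and we do not prove that $\mathscr L(\widetilde\pi)\neq0$.

Earlier work concerns the question of whether an ordinary $V_\pi$ can split at $v$. For elliptic curves this is settled by Serre--Tate theory, and Emerton \cite{Em} related the question to lifting the Frobenius endomorphism. Ghate and Vatsal \cite{GV} obtained generic results in Hida families (see \cite{BGV} for Hilbert forms), and Castella and Wang-Erickson \cite{CWE} treated certain forms congruent to CM forms. The closest results to ours are those of Hida \cite{Hi} and Zhao \cite{Zh}, who prove local indecomposability for nearly ordinary forms of parallel weight two attached to abelian varieties. When $F_v=\Q_p$, part (1) is equivalent to their theorem. When $F_v\neq\Q_p$ it is stronger. Splitting imposes a condition at every embedding of $F_v$, whereas criticality at $\tau$ is a single condition, compatible with local irreducibility. It does not force any new endomorphism to lift, even to a factor of the $p$-divisible group.

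Our argument comes from transcendence theory. Let $A$ be the abelian variety attached to $\pi$ and let $f$ be the Frobenius endomorphism of its reduction. The Hodge line at $\tau$ is spanned by a differential $\omega$ defined over $\Qb$, and criticality gives $f^*\omega=\beta\omega$ with $\beta\in\Qb$. Thus the algebraic differential $\mathrm{pr}_2^*\omega-\beta\,\mathrm{pr}_1^*\omega$ on $A\times A$ has trivial crystalline class on the graph $\Gamma$ of $f$. Theorem \ref{t:ast} shows that such a vanishing always comes from an abelian subvariety in characteristic zero. Its proof has three steps.
\begin{enumerate}
\item (Primitive) The differential is $d\ell$ for a rigid analytic function $\ell$ on the whole tube of $\Gamma$.
\item (Counting) Since $\Gamma$ is proper and has trivial normal bundle, few congruences are needed to make a section of an ample line bundle $p$-adically small along $\ell=0$.
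\item (Zero estimate) The germ of $\ell=0$ at the origin is defined over $\Qb$. By Liouville's inequality such a section vanishes along it to a very high order, which contradicts Philippon's zero estimate \cite{Ph}.
\end{enumerate}

The last step follows the pattern of W\"ustholz's analytic subgroup theorem \cite{Wu}. The usual $p$-adic version of that theorem (see \cite{FP}) starts from the logarithm of an algebraic point. Burungale, Skinner and Wan \cite{BSW} recently used it to prove refined non-vanishing statements for such logarithms. No algebraic point is available in our setting, and $\Gamma$ takes its place. Counting sections on the formal neighbourhood of a proper subvariety is a classical device in algebraization, for which we refer to Bost \cite{Bo}. The passage from (1) to (3) uses the well-known relation between companion forms and the Hodge filtration (see \cite{Ki,BHS,BH}), and a vanishing theorem of Caraiani and Tamiozzo \cite{CT}.

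\setcounter{section}{-1}
\section{Notations and conventions}

We fix an embedding $\Qb\hookrightarrow\Qb_p$ and treat it as an inclusion. We write $\Hom^0$ and $\End^0$ for morphisms of abelian varieties up to isogeny. An abelian variety $A$ over $\Qb$ has \emph{good reduction} if $A_{\Qb_p}$ extends to an abelian scheme over $\overline\Z_p$. Its special fibre is then denoted by $\overline A$.

For an abelian variety $B$ over $\Fb_p$ we let $\rH^1(B)$ be the first crystalline cohomology group of a model of $B$ over a finite field, with scalars extended to $\Qb_p$. A surjection of abelian varieties induces an injection on $\rH^1$. If $A$ has good reduction we identify
\begin{equation}\label{eq:BO}
\rH^1_{\dR}(A)\otimes_{\Qb}\Qb_p=\rH^1(\overline A)
\end{equation}
by the Berthelot--Ogus isomorphism \cite{BO}. This is also the identification given by rigid cohomology \cite{Be}, and it is compatible with the crystalline and de Rham comparison theorems \cite{Ts}.

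We let $d=[F:\Q]$ and let $\Sigma=\bigsqcup_{v\in S_p}\Sigma_v$ be the set of embeddings of $F$ in $\Qb$, partitioned according to the induced place. We fix uniformizers $\varpi_v$ of $F_v$. Normalizations are those of \cite{BDJ}. In particular the cyclotomic character has Hodge--Tate weight $-1$, and parallel weight two means the weight $(k,\mathsf w)=((2,\dots,2),0)$. In that weight $V_\pi$ has Hodge--Tate weights $0$ and $1$ at each embedding.

\part{An analytic subgroup theorem for the special fibre}

\section{Tubes of abelian subvarieties}

In this section we state the transcendence theorem and prove the counting lemma on which it depends.

\subsection{The statement}\label{ss:statement}

Let $G$ be an abelian variety over $\Qb$ and let $\omega\in\rH^0(G,\Omega^1)$. We denote by $H_\omega$ the largest abelian subvariety of $G$ on which $\omega$ vanishes.

\begin{theorem}\label{t:ast}
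Suppose that $G$ has good reduction and let $\Gamma\subset\overline G$ be an abelian subvariety. If the image of $\omega$ in $\rH^1(\Gamma)$ is zero, then $\Gamma$ is contained in the image of $\overline H_\omega\to\overline G$.
\end{theorem}

The form $\omega$ descends to $G/H_\omega$, and its class vanishes on the image of $\Gamma$ in the reduction of this quotient. As $G$ is isogenous to $H_\omega\times G/H_\omega$, it suffices to obtain a contradiction from the assumptions
\begin{equation}\label{eq:assume}
H_\omega=0,\qquad \Gamma\neq0,\qquad \omega\mapsto0\in\rH^1(\Gamma).
\end{equation}
These remain in force until the end of \S\ref{s:proof}. Put $g=\dim G$ and $c=g-\dim\Gamma$. Since $\omega\neq0$, its class in $\rH^1(\overline G)$ is non-zero, so $\Gamma\neq\overline G$. Therefore $1\leqslant c\leqslant g-1$.

Choose a number field $F_0$ over which $G$ and $\omega$ are defined. Choose a finite extension $L_0$ of $\Q_p$ containing $F_0$, with uniformizer $\varpi$ and residue field $\kappa$, such that $G_{L_0}$ extends to an abelian scheme $\cG$ over $\cO_{L_0}$ and $\Gamma$ is defined over $\kappa$. Let $L=L_0(t)$ with $t^3=\varpi$.

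\subsection{A primitive on the tube}

Let $]\Gamma[$ be the open subspace of $G_L^{\mathrm{an}}$ formed by the points which reduce into $\Gamma$.

\begin{lemma}\label{l:primitive}
There is a rigid analytic function $\ell$ on $]\Gamma[$ such that $d\ell=\omega$ and $\ell(0)=0$.
\end{lemma}

\begin{proof}
As $\Gamma$ is proper and $\cG$ is smooth, the hypercohomology of the de Rham complex of $]\Gamma[$ is the rigid cohomology of $\Gamma$. Restriction to $]\Gamma[$ induces the pullback from $\overline G$ to $\Gamma$ (see \cite{Be}). Hence $\omega$ has trivial class in $\rH^1(]\Gamma[,\Omega^\bullet)$. The quotient of the space of global closed $1$-forms by $d\,\rH^0(]\Gamma[,\cO)$ injects into this group, so $\omega$ has a global primitive. We subtract from it its value at the origin.
\end{proof}

\subsection{A formal model}\label{ss:model}

Cover $\Gamma$ by affine open subsets $\operatorname{Spec}R$ of $\cG$ on which the ideal of $\Gamma$ is $(\varpi,y_1,\dots,y_c)$, for a smooth morphism $y:\operatorname{Spec}R\to\mathbb A^c$. Put
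\[
\gT_R=\operatorname{Spf}\,(\widehat R\otimes_{\cO_{L_0}}\cO_L)\langle Y_1,\dots,Y_c\rangle/(tY_1-y_1,\dots,tY_c-y_c).
\]
This is the completed base change of $y$ by $Y\mapsto tY$. It is therefore smooth over $\cO_L$. Its special fibre is $(\Gamma\cap\operatorname{Spec}R)\times\mathbb A^c$, and its generic fibre is the locus $|y_i|\leqslant|t|$.

On an overlap, two choices of $y$ are related by $y'=ay+\varpi b$, for a matrix $a$ and a vector $b$ of regular functions. The restriction of $a$ to $\Gamma$ is the transition matrix of the conormal bundle $N^\vee$ of $\Gamma$ in $\cG_\kappa$. The charts glue by
\begin{equation}\label{eq:glue}
Y'=aY+t^2b
\end{equation}
to a quasi-compact smooth formal scheme $\gT$ over $\cO_L$. It maps to $\cG$, and its generic fibre is contained in $]\Gamma[$. By \eqref{eq:glue} the ideals $(t,Y_1,\dots,Y_c)$ glue to an ideal $\cJ\subset\cO_\gT$, and $\cO_\gT/\cJ=\cO_\Gamma$.

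\begin{lemma}\label{l:graded}
There is an isomorphism of graded algebras
\[
\bigoplus_{j\geqslant0}\cJ^j/\cJ^{j+1}\simeq\cO_\Gamma\otimes_\kappa\kappa[Z_0,\dots,Z_c].
\]
\end{lemma}

\begin{proof}
The ideal $\cJ$ is locally generated by a regular sequence, so the left hand side is the symmetric algebra of $\cJ/\cJ^2$. Since $t^2\in\cJ^2$, formula \eqref{eq:glue} gives $\cJ/\cJ^2\simeq\cO_\Gamma\cdot t\oplus N^\vee$. The conormal bundle of an abelian subvariety is trivialized by translations.
\end{proof}

\subsection{Counting sections}

Fix a very ample line bundle $\cL$ on $G$ over $F_0$ and extend it to $\cG$. After multiplying $\omega$ by a power of $p$, we may assume that $\ell\in\rH^0(\gT,\cO_\gT)$. For positive integers $D$ and $U$ put
\[
Q(D,U)=\rH^0\big(\gT,\ \cL^{D}\otimes\cO_\gT/(\cJ^U+\ell\cO_\gT)\big).
\]
All implied constants below are independent of $D$ and $U$.

\begin{lemma}\label{l:count}
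The group $Q(D,U)$ is finite and $\log|Q(D,U)|\ll D^{g-c}U^c$.
\end{lemma}

\begin{proof}
The function $\ell$ is not identically zero near the origin. By Krull's intersection theorem there is a largest integer $m$ such that $\ell\in\rH^0(\gT,\cJ^m)$. As $\rH^0(\Gamma,\cO_\Gamma)=\kappa$, Lemma \ref{l:graded} identifies the class of $\ell$ modulo $\cJ^{m+1}$ with a non-zero homogeneous polynomial $\bar\ell\in\kappa[Z_0,\dots,Z_c]$ of degree $m$. In particular $\bar\ell$ is nowhere a zero divisor in the graded algebra, so it generates the ideal of initial forms of $\ell\cO_\gT$.

It follows that the $\cJ$-adic filtration of $\cO_\gT/(\cJ^U+\ell\cO_\gT)$ has graded pieces
\[
\cO_\Gamma\otimes_\kappa\big(\kappa[Z_0,\dots,Z_c]/(\bar\ell)\big)_j,\qquad 0\leqslant j<U.
\]
These are free $\cO_\Gamma$-modules. The sum of their ranks is the number of monomials in $c+1$ variables with degree in $[U-m,U-1]$, which is at most $mU^c$. By left exactness of $\rH^0$, the length of $Q(D,U)$ over $\cO_L$ is at most $mU^c\dim_\kappa\rH^0(\Gamma,\cL^D)\ll U^cD^{g-c}$.
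\end{proof}

\section{Proof of the analytic subgroup theorem}\label{s:proof}

We construct a section of $\cL^D$ which vanishes to a high order along the hyperplane $W=\ker\omega\subset\Lie G$, and compare it with a zero estimate.

\subsection{The auxiliary section}

Put $\theta=\frac{2g-1}{2g-3}$. Since $c\leqslant g-1$ we have
\begin{equation}\label{eq:theta}
c(\theta-1)<\theta\qquad\text{and}\qquad\theta>\frac{g}{g-1}.
\end{equation}
We let $D$ tend to infinity and set $U=\lfloor D^\theta\rfloor$ and $T=\lfloor U/(\log U)^2\rfloor$. Then
\begin{equation}\label{eq:T}
T\log T=o(U),\qquad D=o(T),\qquad D^g=o(T^{g-1}).
\end{equation}

Let $X_0,\dots,X_n$ be an $F_0$-basis of $\rH^0(G,\cL)$ with $X_0(0)\neq0$, scaled so that each $X_j$ extends to $\cG$. Among the monomials of degree $D$ in the $X_j$, choose a maximal family $M_1,\dots,M_h$ which is linearly independent in $\rH^0(G,\cL^D)$. We have $D^g\ll h\ll D^g$.

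\begin{lemma}\label{l:aux}
There is a non-zero section $s=\sum a_iM_i$, with $a_i\in\Z$ and $\log\max|a_i|=o(U)$, whose image in $Q(D,U)$ is zero.
\end{lemma}

\begin{proof}
Let $B=\lceil|Q(D,U)|^{1/h}\rceil$. There are $(B+1)^h>|Q(D,U)|$ sums $\sum a_iM_i$ with $0\leqslant a_i\leqslant B$. Two of them have the same image, and we take their difference. By Lemma \ref{l:count} we have $\log B\ll1+(U/D)^c$, and this is $o(U)$ by \eqref{eq:theta}.
\end{proof}

\subsection{Vanishing along the hyperplane}

Let $\partial_1,\dots,\partial_{g-1}$ be an $F_0$-basis of $W$, viewed as commuting invariant derivations on $G$. The existence of such a basis is the only use we make of the algebraicity of $\omega$. Put $x_j=X_j/X_0$ and $P=s/X_0^D$, a polynomial in the $x_j$ of degree at most $D$.

\begin{proposition}\label{p:vanish}
For $D$ large, $(\partial^\mu P)(0)=0$ for every $\mu\in\Z_{\geqslant0}^{g-1}$ with $|\mu|\leqslant T$.
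\end{proposition}

\begin{proof}
Write $\xi=(\partial^\mu P)(0)\in F_0$. We first bound $\xi$ $p$-adically. Choose a chart $\operatorname{Spec}R$ as in \S\ref{ss:model} which contains the zero section and on which $\cL$ has a generator $\epsilon$. The map $\mathbf e(z)=\exp_G(\sum z_i\partial_i)$ is analytic on a polydisc $|z_i|\leqslant\rho$. Since $y_i(0)\in\varpi\cO_{L_0}$, we can choose $\rho\leqslant1$, independently of $D$, so that on this polydisc
\begin{itemize}
\item $\mathbf e$ takes values in the generic fibre of $\gT_R$, and $|Y_i\circ\mathbf e|\leqslant|t|$;
\item $|(X_0/\epsilon)\circ\mathbf e|$ is a non-zero constant.
\end{itemize}
We have $\ell\circ\mathbf e=0$, because $\mathbf e^*\omega=0$ and $\ell(0)=0$. By Lemma \ref{l:aux} the function $s/\epsilon^D$ on $\gT_R$ lies in $\cJ^U+\ell\cO_\gT$. Thus $|(s/\epsilon^D)\circ\mathbf e|\leqslant|t|^U$ on the polydisc. The coefficient of $z^\mu$ in $P\circ\mathbf e$ is $\xi/\mu!$, so Cauchy's inequality gives
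\begin{equation}\label{eq:upper}
\log|\xi|_p\leqslant U\log|t|_p+O(D+T).
\end{equation}

We next bound the height of $\xi$. The $x_j$ generate the coordinate ring of the affine open subset $X_0\neq0$ of $G$, and this ring is stable under the $\partial_i$. Having scaled the $\partial_i$ by a fixed integer, we may write each $\partial_ix_j$ as a polynomial in $x_1,\dots,x_n$ with coefficients in $\cO_{F_0}$. Applying $\partial_i$ to a polynomial of degree at most $D'$ then raises the degree by $O(1)$. At each complex embedding it multiplies the sum of the absolute values of the coefficients by $O(D')$.

Hence $\partial^\mu P$ is a polynomial of degree $O(T)$ with integral coefficients. Evaluating at the origin, we find a positive integer $q$ such that $q\xi\in\cO_{F_0}$ and all conjugates of $q\xi$ have absolute value at most
\[
h\cdot\max|a_i|\cdot\exp(O(T\log T))=\exp(o(U)).
\]
If $\xi\neq0$, then $|\xi|_p\geqslant|q\xi|_p\geqslant|\mathrm N_{F_0/\Q}(q\xi)|^{-1}\geqslant\exp(-o(U))$, uniformly in $\mu$. By \eqref{eq:T} this contradicts \eqref{eq:upper} when $D$ is large.
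\end{proof}

\subsection{The zero estimate}

We use the following case of \cite[Th\'eor\`eme 2.1]{Ph}.

\begin{theorem}[Philippon]\label{t:philippon}
Let $G\subset\mathbb P^n$ be a complex abelian variety of dimension $g$ and let $W\subset\Lie G$ be a subspace. Suppose that a form of degree $D$, not identically zero on $G$, vanishes at the origin to order at least $gT'+1$ along $W$. Then there is an abelian subvariety $H\neq G$ such that
\[
T'^{\,\dim W/(W\cap\Lie H)}\,D^{\dim H}\leqslant C\,D^g,
\]
where $C$ depends only on $G\subset\mathbb P^n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:ast}]
By Proposition \ref{p:vanish} we may apply Theorem \ref{t:philippon} to $s$, with $T'=\lfloor T/g\rfloor$. The resulting $H$ is defined over $\Qb$, as is every abelian subvariety of $G_{\mathbb C}$.

If $H=0$ we obtain $T^{g-1}\ll D^g$. If $H\neq0$, then $\Lie H\not\subset W$ because $H_\omega=0$. As $W$ is a hyperplane, $W/(W\cap\Lie H)$ then has dimension $g-\dim H>0$, and we obtain $T\ll D$. Both conclusions contradict \eqref{eq:T}, so \eqref{eq:assume} is impossible.
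\end{proof}

\section{Eigendifferentials}

We now put Theorem \ref{t:ast} in the form needed for Hilbert cusp forms. Let $M\subset\Qb$ be a number field. Let $A$ be an abelian variety over $\Qb$ with good reduction, together with an embedding $M\hookrightarrow\End^0(A)$. Let $\omega\in\rH^0(A,\Omega^1)$ be a non-zero form such that $a^*\omega=a\,\omega$ for all $a\in M$.

\begin{theorem}\label{t:eigen}
Suppose that $M$ is its own commutant in $\End^0(A)$. Then the map
\[
\Qb\otimes_M\End^0(\overline A)\longrightarrow\rH^1(\overline A),\qquad \beta\otimes f\longmapsto\beta\,f^*\omega,
\]
is injective. Here $M$ acts on $\End^0(\overline A)$ by composition on the left.
\end{theorem}

\begin{proof}
Let $f_1,\dots,f_r\in\End(\overline A)$ be linearly independent over $M$, and suppose that $\sum\beta_if_i^*\omega=0$ with $\beta_i\in\Qb$. Put $G=A^r$ and $\Omega=\sum\beta_i\,\mathrm{pr}_i^*\omega$. Let $\Gamma\subset\overline G$ be the image of $(f_1,\dots,f_r)$. The class of $\Omega$ vanishes in $\rH^1(\Gamma)$, since this group injects into $\rH^1(\overline A)$. By Theorem \ref{t:ast}, $\Gamma$ lies in the image of $\overline H_\Omega$.

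The form $\Omega$ is an eigenvector for the diagonal action of $M$, so $H_\Omega$ is stable under $M$. Take a projector $\varepsilon_0\in\End^0(G)$ onto $H_\Omega$, and bases $(b_j)$, $(b_j')$ of $M$ over $\Q$ which are dual for the trace form. Then $\varepsilon=\sum b_j\varepsilon_0b_j'$ commutes with $M$, and it is again a projector onto $H_\Omega$ because $\sum b_jb_j'=1$. By hypothesis $\varepsilon\in\mathrm M_r(M)$.

As $1-\varepsilon$ kills $H_\Omega$, its reduction kills $\Gamma$. Each row $(a_1,\dots,a_r)$ of $1-\varepsilon$ therefore satisfies $\sum a_if_i=0$, and so is zero. Hence $H_\Omega=G$. This means that $\Omega=0$, and all the $\beta_i$ vanish.
\end{proof}

\part{Non-criticality and the Trivial Zero Conjecture}

From now on $\pi$ is a cuspidal automorphic representation of $\GL_2$ over $F$, of parallel weight two and without complex multiplication.

\section{The position of the Hodge filtration}

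In this section we realize the Weil group action by endomorphisms of the reduction, and deduce the first two parts of the Main Theorem.

\subsection{Hodge lines and refinements}

\begin{definition}\label{d:geometric}
We call $\pi$ \emph{geometric} if there are a number field $M\subset\Qb$, an abelian variety $A$ over $F$ of dimension $[M:\Q]$ and an embedding $M\hookrightarrow\End^0(A)$ such that
\[
V_\pi\simeq\rH^1_{\text{\'et}}(A_{\overline F},\Q_p)\otimes_{M\otimes\Q_p}\Qb_p.
\]
\end{definition}

If $d$ is odd or if $\pi$ is in the discrete series at a finite place, one finds $A$ in the Jacobian of a Shimura curve \cite{Ca}.

Fix $v\in S_p$ and $\tau\in\Sigma_v$, and use $\tau$ to regard $\Qb_p$ as an algebraic closure of $F_v$. Let $\mathsf D_\tau$ be the $\tau$-component of $\mathrm D_{\dR}(V_\pi|_{\mathrm G_{F_v}})$. It is a plane over $\Qb_p$, and we call $\Fil^1\mathsf D_\tau$ the \emph{Hodge line} at $\tau$. Fontaine's construction \cite{Fo} endows $\mathsf D_\tau$ with a Weil--Deligne representation $(r,N)$ of the Weil group $W_v$. Its Frobenius semisimplification corresponds to $\pi_v$ (see \cite{Sa,Sk}).

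As in \cite{BDJ}, a refinement of $\pi_v$ is a one-dimensional subrepresentation $\nu_v$ of $(r,N)$. It is \emph{regular} if $\pi_v$ is a twist of the Steinberg representation or a principal series with two distinct characters. The line is then determined by the character $\nu_v$, and it comes from a submodule of rank one of $\mathrm D_{\mathrm{pst}}(V_\pi|_{\mathrm G_{F_v}})$.

\begin{definition}
A regular refinement is \emph{critical at $\tau$} if its line is $\Fil^1\mathsf D_\tau$. Equivalently, the filtration induced on the submodule has its jump at $\tau$ in degree $1$.
\end{definition}

\subsection{The Weil group and the special fibre}

Suppose that $\pi$ is geometric and put $A^\tau=A\otimes_{F,\tau}\Qb$. The de Rham comparison theorem identifies $\mathsf D_\tau$ with the subspace of $\rH^1_{\dR}(A^\tau)\otimes\Qb_p$ on which $M$ acts through the inclusion $M\subset\Qb$. In particular the Hodge line is spanned by a form $\omega\in\rH^0(A^\tau,\Omega^1)$ defined over $\Qb$.

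\begin{lemma}\label{l:commutant}
The field $M$ is its own commutant in $\End^0(A^\tau)$.
\end{lemma}

\begin{proof}
The representation $V_\pi$ is irreducible. Suppose that its restriction to an open normal subgroup is reducible. The restriction is then a sum of two characters, which are distinct because their Hodge--Tate weights are. So $V_\pi$ is induced from a quadratic extension and $\pi$ has complex multiplication, contrary to our assumption.

Thus $V_\pi$ is irreducible on every open subgroup. If $C$ denotes the commutant of $M$, then $C\otimes_M\Qb_p$ acts faithfully on $V_\pi$ and commutes with an open subgroup. Schur's lemma gives $C=M$.
\end{proof}

\begin{lemma}\label{l:weil}
Suppose that $N=0$. Then $A^\tau$ has good reduction. For each $w\in W_v$ there is an invertible $f_w\in\End^0(\overline{A^\tau})$, commuting with $M$, such that $r(w)=f_w^*$ on $\mathsf D_\tau$.
\end{lemma}

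\begin{proof}
The representation $\pi_v$ is not a twist of the Steinberg representation. By local-global compatibility, inertia at $v$ acts through a finite quotient on the Tate module of $A$ at any prime other than $p$. So $A$ acquires good reduction over a finite Galois extension of $F_v$. Let $I'$ be the inertia group of that extension.

Let $w\in W_v$ map to a positive power of the geometric Frobenius. The closed subgroup generated by $w$ and $I'$ is open in $\mathrm G_{F_v}$ and meets inertia in $I'$. Its fixed field $F_w$ is therefore a finite extension of $F_v$ over which $A$ has good reduction, and $w$ is a geometric Frobenius of $F_w$. By Fontaine's construction $r(w)$ is the linearized crystalline Frobenius over $F_w$. Under \eqref{eq:BO} this is the pullback by the Frobenius endomorphism of the reduction of $A_{F_w}$, which we take as $f_w$. Since such elements $w$ generate the group $W_v$, the lemma follows.
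\end{proof}

\subsection{Non-criticality}

\begin{proposition}\label{p:weil}
Suppose that $\pi$ is geometric and that $N=0$. Let $\mathfrak A\subset\End(\mathsf D_\tau)$ be the $\Qb$-span of $r(W_v)$. Then no non-zero element of $\mathfrak A$ annihilates the Hodge line.
\end{proposition}

\begin{proof}
Suppose that $u=\sum\beta_ir(w_i)$ satisfies $u\,\omega=0$. By Lemmas \ref{l:commutant} and \ref{l:weil} and Theorem \ref{t:eigen}, the element $\sum\beta_i\otimes f_{w_i}$ of $\Qb\otimes_M\End^0(\overline{A^\tau})$ is zero. For every $x\in\mathsf D_\tau$ the map $\beta\otimes f\mapsto\beta f^*x$ is well defined on this tensor product, since $M$ acts on $x$ through $M\subset\Qb$. Hence $ux=0$ for all $x$.
\end{proof}

By Lemma \ref{l:weil} the eigenvalues of the $r(w)$ are algebraic when $N=0$. If $r$ is irreducible it thus has a model over $\Qb$, unique up to homothety. This gives $\mathbb P(\mathsf D_\tau)$ a canonical $\Qb$-structure.

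\begin{theorem}\label{t:galois}
Suppose that $\pi$ is geometric. Let $v\in S_p$ and $\tau\in\Sigma_v$.
\begin{enumerate}
\item No regular refinement of $\pi_v$ is critical at $\tau$.
\item If $\pi_v$ is supercuspidal, the Hodge line is not a $\Qb$-point of $\mathbb P(\mathsf D_\tau)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose first that $N\neq0$, so that the refinement is $\ker N$. The two slopes of $\varphi$ have sum $1$, and they differ by $1$ because $N\varphi=p\varphi N$. So $\ker N$ has slope $0$. By weak admissibility the sum of its filtration jumps is at most $0$. Each jump is $0$ or $1$, so all of them are $0$.

Suppose now that $N=0$. By regularity some $r(w)$ is not a scalar. Then $r(w)-\nu_v(w)$ is a non-zero element of $\mathfrak A$ which annihilates the line of the refinement. By Proposition \ref{p:weil} this line is not the Hodge line.

(2) Here $N=0$ and $r$ is irreducible. By Burnside's theorem $\mathfrak A$ is the full endomorphism algebra of a $\Qb$-model of $r$. Every line defined over $\Qb$ is therefore annihilated by a non-zero element of $\mathfrak A$, and Proposition \ref{p:weil} applies again.
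\end{proof}

\begin{remark}
Both regularity and the absence of complex multiplication are needed in (1). If $r$ is scalar and $N=0$, then every line is a refinement, including the Hodge line. If $\pi$ has complex multiplication by a field in which $v$ splits, then $V_\pi|_{\mathrm G_{F_v}}$ is a sum of two characters, and at each $\tau$ one of them carries the Hodge line.
\end{remark}

\section{Overconvergent cohomology and trivial zeros}

In this section $p$ is odd, $\pi$ has trivial central character and Iwahori fixed vectors above $p$, and the reduction of $V_\pi$ has non-solvable image. We fix a regular refinement $\widetilde\pi=(\pi,\{\nu_v\}_{v\in S_p})$ and put $\alpha_v=\nu_v(\varpi_v)$. We show that a failure of the cohomological comparison makes $\widetilde\pi$ critical at some embedding.

\subsection{Companion classes}

We use the following objects from \cite[\S\S1--2]{BDJ}, with coefficients in a large finite extension $L$ of $\Q_p$ whose ring of integers is $\cO$:
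\begin{itemize}
\item the Hilbert modular variety $Y_K$ of the level attached to $\widetilde\pi$, for which $K_p$ is the Iwahori subgroup;
\item the weight space, of dimension $d+1$, and for each weight $\lambda$ the module $\cD_\lambda$ of locally analytic distributions on $\cO_F\otimes\Z_p$;
\item the maximal ideal $\gm=\gm_{\widetilde\pi}$ of the Hecke algebra, which contains the $U_{\varpi_v}-\alpha_v$.
\end{itemize}
A maximal ideal in subscript denotes the generalized eigenspace in the finite slope part of the cohomology. By definition \cite[Def.~2.12]{BDJ}, $\widetilde\pi$ is non-critical in the cohomological sense if the map
\begin{equation}\label{eq:spec}
\rH^\bullet_c(Y_K,\cD_{((2,\dots,2),0)})_\gm\longrightarrow\rH^\bullet_c(Y_K,L)_\gm
\end{equation}
is an isomorphism.

For $J\subset\Sigma$ let $\lambda_J$ be the weight $(k,0)$ with $k_\sigma=0$ for $\sigma\in J$ and $k_\sigma=2$ otherwise. Let $\gm_J$ be obtained from $\gm$ by replacing each $\alpha_v$ with $\alpha_v\prod_{\sigma\in J\cap\Sigma_v}\sigma(\varpi_v)^{-1}$.

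\begin{lemma}\label{l:bgg}
If $\rH^\bullet_c(Y_K,\cD_{\lambda_J})_{\gm_J}=0$ for every non-empty $J$, then \eqref{eq:spec} is an isomorphism.
\end{lemma}

\begin{proof}
In weight two the locally analytic BGG resolution \cite[\S3.3]{Ur} is dual to the de Rham complex of $\cO_F\otimes\Z_p$. Indeed the forms $f\bigwedge_{\sigma\in J}dz_\sigma$ transform under $K_p$ with weight $\lambda_J$. We get an exact sequence
\[
0\to\cD_{\lambda_\Sigma}\to\cdots\to\bigoplus_{|J|=1}\cD_{\lambda_J}\to\cD_{\lambda_\varnothing}\to\cD^{\mathrm{sm}}\to0,
\]
where $\cD^{\mathrm{sm}}$ is the dual of the locally constant functions. The substitution $z\mapsto\varpi_vz$ multiplies $dz_\sigma$ by $\sigma(\varpi_v)$ for $\sigma\in\Sigma_v$. So the induced maps on cohomology are Hecke equivariant once $U_{\varpi_v}$ is multiplied by $\prod_{\sigma\in J\cap\Sigma_v}\sigma(\varpi_v)$ on the term $\cD_{\lambda_J}$.

Under our hypothesis $\cD_{\lambda_\varnothing}$ and $\cD^{\mathrm{sm}}$ therefore have the same cohomology at $\gm$. Finally $\cD^{\mathrm{sm}}\to L$ induces an isomorphism on finite slope parts \cite[Lem.~4.3.8]{Ur}.
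\end{proof}

\subsection{Concentration in the middle degree}

Caraiani and Tamiozzo \cite[Thm.~A]{CT} prove the following. Let $p$ be odd, let $K'$ be a neat level, and let $\overline\gm$ be a maximal ideal of the integral spherical Hecke algebra whose mod $p$ Galois representation has non-solvable image. Then $\rH^i_c(Y_{K'},\mathbb F_p)_{\overline\gm}=0$ for $i\neq d$.

\begin{lemma}\label{l:concentration}
For every $J$ and every $i\neq d$ we have $\rH^i_c(Y_K,\cD_{\lambda_J})_{\gm_J}=0$.
\end{lemma}

\begin{proof}
Let $\mathbb T$ be the spherical Hecke algebra over $\cO$ away from $p$ and the level. Let $\chi:\mathbb T\to\cO$ be the character given by $\pi$, and let $\overline\gm$ be the maximal ideal containing $\ker\chi$.

Let $\mathcal M$ be a finite smooth $\cO[K_p]$-module with trivial action of the centre. It becomes constant on a covering $Y_{K'}\to Y_K$, where $K'$ is neat and differs from $K$ only at $p$. We take the covering to be Galois. Its group $\Delta$ acts freely, so $\mathrm R\Gamma_c(Y_K,\mathcal M)$ is given both by the derived $\Delta$-invariants and by the derived $\Delta$-coinvariants of $\mathrm R\Gamma_c(Y_{K'},\mathcal M)$. After localization at $\overline\gm$, the first description gives vanishing for $i<d$ and the second gives vanishing for $i>d$.

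There are only finitely many simple modules $\mathcal M$. So the groups $\rH^i_c(Y_K,\mathcal M)$ with $i\neq d$ are supported on a finite set of maximal ideals, which is independent of $\mathcal M$ and does not contain $\overline\gm$. Choose $T_0\in\overline\gm$ outside all of them and put $T_1=T_0-\chi(T_0)$. Then $T_1$ lies in $\ker\chi$ and acts invertibly on all these groups.

The finite slope cohomology of $\cD_{\lambda_J}$ can be computed with the dual of the Banach space of $n$-locally analytic functions, for any large $n$. The unit ball of this dual is an inverse limit of modules $\mathcal M$ as above, and its cohomology is the inverse limit of their finite cohomology groups. Thus $T_1$ acts invertibly on the finite slope part of $\rH^i_c(Y_K,\cD_{\lambda_J})$ for $i\neq d$. Since $T_1\in\gm_J$, the lemma follows.
\end{proof}

\subsection{Companion classes and the Hodge filtration}

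\begin{proposition}\label{p:companion}
If $\rH^\bullet_c(Y_K,\cD_{\lambda_J})_{\gm_J}\neq0$, then $\nu_v$ is critical at $\tau$ for all $v\in S_p$ and all $\tau\in J\cap\Sigma_v$.
\end{proposition}

\begin{proof}
We first place the eigensystem $\gm_J$ in a family. Let $h$ be its $U_p$-slope. Over a small connected affinoid neighbourhood $\cU$ of $\lambda_J$, the cohomology of slope at most $h$ is computed by a perfect complex of $\cO(\cU)$-modules. This complex carries a Hecke action in the derived category and is compatible with specialization of the weight \cite{Ur,Ha,BH}.

After shrinking $\cU$, an idempotent of the Hecke algebra cuts out the direct summand whose fibre at $\lambda_J$ is the $\gm_J$-part. By Lemma \ref{l:concentration} this fibre is concentrated in degree $d$. Shrinking $\cU$ again, the summand is therefore a non-zero free $\cO(\cU)$-module placed in degree $d$. Let $\cZ$ be the reduced affinoid defined by the image of the Hecke algebra in the endomorphisms of this module. It is finite over $\cU$, each of its irreducible components surjects onto $\cU$, and it has a single point $y$ above $\lambda_J$.

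The cohomological weights $(k,\mathsf w)\in\cU$ with all $k_\sigma>h+1$ are Zariski dense in $\cU$. The points of $\cZ$ above them are thus Zariski dense, and they are classical by \cite[Thm.~2.7]{BDJ}. Their Galois representations are interpolated by a pseudo-character on $\cZ$, whose value at $y$ is the trace of the absolutely irreducible $V_\pi$. After a last shrinking of $\cU$ it is the trace of a representation $\rho_\cZ:\mathrm G_F\to\GL_2(\cO(\cZ))$ with irreducible specializations (see \cite[Ch.~7]{BC} and \cite[\S5.1]{BDJ}). In particular the classical points of $\cZ$ are cuspidal.

Fix $v\in S_p$. Let $\delta:F_v^\times\to\cO(\cZ)^\times$ be the character which sends $\varpi_v$ to $U_{\varpi_v}$ and sends a unit $x$ to the value of the universal weight on $\operatorname{diag}(x,1)$. At a point $z$ of algebraic weight $(k,\mathsf w)$ we can write
\[
\delta_z(x)=\nu_z(x)\prod_{\sigma\in\Sigma_v}\sigma(x)^{(k_\sigma+\mathsf w-2)/2}
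\]
with $\nu_z$ unramified. Let $\cR(\delta_z)$ be the corresponding $(\varphi,\Gamma)$-module of rank one over the Robba ring.

If $z$ is classical, local-global compatibility shows that $\nu_z(\varpi_v)$ is an eigenvalue of the linearized Frobenius on $\mathrm D_{\cris}(\rho_z|_{\mathrm G_{F_v}})$. Moreover, at each $\sigma$ the Hodge--Tate weight $(2-\mathsf w-k_\sigma)/2$ of $\delta_z$ is the smaller of the two weights of $\rho_z$. Hence
\begin{equation}\label{eq:hom}
\Hom_{(\varphi,\Gamma)}\big(\cR(\delta_z),\mathrm D^\dagger_{\rig}(\rho_z|_{\mathrm G_{F_v}})\big)\neq0.
\end{equation}
By \cite[Thms.~4.4.3 and 4.4.5]{KPX}, the cohomology of a $(\varphi,\Gamma)$-module over an affinoid is computed by a perfect complex whose formation commutes with base change. Condition \eqref{eq:hom} is therefore Zariski closed on $\cZ$, and so it holds at $y$.

At $y$ we have $\rho_y=V_\pi$ and $\delta_y(x)=\nu_v(x)\prod_{\sigma\in J\cap\Sigma_v}\sigma(x)^{-1}$. A non-zero map in \eqref{eq:hom} is injective. It induces an injection
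\[
\mathrm D_{\cris}(\cR(\delta_y))\hookrightarrow\mathrm D_{\cris}(V_\pi|_{\mathrm G_{F_v}})
\]
which respects Frobenius and the filtrations. On the source the linearized Frobenius is $\alpha_v$, and the filtration jumps in degree $1$ at each $\tau\in J\cap\Sigma_v$. By regularity the image is the submodule defined by $\nu_v$. Its $\tau$-component is thus contained in $\Fil^1\mathsf D_\tau$.
\end{proof}

\subsection{The Trivial Zero Conjecture}

\begin{theorem}\label{t:coh}
Under the assumptions of this section, suppose that $\pi$ is geometric. Then \eqref{eq:spec} is an isomorphism and the eigenvariety is \'etale over the weight space at $\widetilde\pi$. The function $L_p(\widetilde\pi,s)$ vanishes to order at least $e$ at $s=1$ and satisfies \eqref{eq:tz}.
\end{theorem}

\begin{proof}
By Theorem \ref{t:galois} and Proposition \ref{p:companion} we have $\rH^\bullet_c(Y_K,\cD_{\lambda_J})_{\gm_J}=0$ for every non-empty $J$. Lemma \ref{l:bgg} shows that \eqref{eq:spec} is an isomorphism. For a regular refinement with this property, \'etaleness is \cite[Thm.~2.14]{BDJ}. When moreover $\pi$ has trivial central character and Iwahori fixed vectors above $p$, the last assertion is \cite[Thm.~7.1]{BDJ}.
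\end{proof}

\end{document}
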